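\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\tr}{\operatorname{tr}}

\title{Unrecognizable homotopy types for certain virtually free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a virtually free group $G$ and a finite 2--complex $K$ with fundamental group $G$ such that no algorithm decides whether a given finite 2--complex with the same fundamental group and Euler characteristic is homotopy equivalent to $K$. The proof embeds the word problem of an arbitrary finitely presented group in a bias invariant. We also show that in every dimension $n\ge 4$ there is a closed smooth manifold that cannot be recognized, up to homotopy equivalence, homeomorphism or diffeomorphism, among the closed manifolds with fundamental group $G$.
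\end{abstract}

\maketitle

\section{Introduction}

The homotopy classification program for 2--complexes asks for the homotopy types of finite 2--complexes with a prescribed fundamental group $G$ and a prescribed Euler characteristic (see Hog-Angeloni, Metzler and Sieradski \cite{HMS}). We write $\chi_{\min}(G)$ for the least Euler characteristic that occurs. If $G$ is free then there is one homotopy type on each level (Bass \cite{Bass}, Wall \cite{Wall}). If $G$ is finite then there are finitely many, by the Jordan--Zassenhaus theorem. Since one can search for a homotopy equivalence, the homotopy problem on a given level is decidable in both cases. For other groups a level can contain infinitely many homotopy types. This was shown by Lustig \cite{Lustig}, for the trefoil group by Harlander and Jensen \cite{HJ}, and on arbitrarily high levels by Nicholson \cite{Nicholson}. These examples leave open the possibility of an effective classification, at least for groups that are well understood.

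We show that this possibility fails for the simplest class that contains both the free and the finite groups. There is a single virtually free group for which the homotopy problem is undecidable on the minimal level (Corollary~\ref{cor:main}). We use this to obtain a version of Markov's theorem on the homeomorphism problem in which the fundamental group is fixed and virtually free (Theorem~\ref{thm:manifolds} and Corollary~\ref{cor:manifolds}).

By \emph{Andrews--Curtis moves} on a presentation we mean inverting a relator, conjugating it, or multiplying it by another relator. Such moves give 3--deformations, and hence simple homotopy equivalences, of the associated 2--complexes. We denote the empty word by $1$.

\begin{thm}\label{thm:main}
Let $Q$ be a finitely presented group. There are a finite generating set $\mathbf t_0$ of $Q$, a finitely generated virtually free group $G$, and an algorithm that assigns to each word $w$ in $\mathbf t_0$ a finite presentation $\mathcal P_w$ of $G$, with the following properties. All $\mathcal P_w$ have the same generators and the same relation subgroup. The 2--complex $K_w$ built on $\mathcal P_w$ has Euler characteristic $\chi_{\min}(G)$. Moreover the following are equivalent:
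\begin{enumerate}
\item[(a)] $w=1$ in $Q$;
\item[(b)] $\mathcal P_w$ and $\mathcal P_1$ are related by Andrews--Curtis moves;
\item[(c)] $K_w$ and $K_1$ are homotopy equivalent.
\end{enumerate}
\end{thm}

\begin{corollary}\label{cor:main}
There are a virtually free group $G$ and a finite 2--complex $K$ with fundamental group $G$ such that no algorithm decides whether a finite 2--complex with fundamental group $G$ and Euler characteristic $\chi(K)=\chi_{\min}(G)$ is homotopy equivalent to $K$. This remains true if an isomorphism of fundamental groups is part of the input. It also holds for simple homotopy equivalence and for 3--deformation.
\end{corollary}

\begin{proof}
By the Novikov--Boone theorem (see \cite[Chapter IV]{LS}) we can choose $Q$ with unsolvable word problem. Take $K=K_1$ and use the complexes $K_w$ as input. The last two equivalence relations lie between (b) and (c).
\end{proof}

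The word, conjugacy and membership problems of $G$ are all solvable, so the difficulty has to come from the second homotopy module. The coefficients of the identities among the relators of a presentation generate a two-sided ideal of $\Z G$, and minimal presentations are distinguished by a determinant over the quotient ring. If an element of finite order commutes with $r$, then $r-1$ is typically such a coefficient. We build a graph of finite groups in which the elements of finite order commute with the relators of $Q$. The relevant quotient ring is then $(\Z/4)[Q*\Z]$.

The determinant in question is a form of the bias invariant of Metzler \cite{Metzler} and Sieradski \cite{Sieradski}. It was applied to 4--manifolds by Kreck and Schafer \cite{KS} and by Hambleton and Nicholson \cite{HaN}. The work closest to ours is that of Hofmann and Nicholson \cite{HoN}, who obtain infinite families of 2--complexes and 4--manifolds from presentations of $(\Z/4)^4*\Z$. The three relators \eqref{eq:three} below are theirs, with a different conjugating element. The use of a power relator to force a commutation relation, as in Lemma~\ref{lem:AC}, goes back to Hog-Angeloni and Metzler \cite{HM}. What is new here is that every finitely presented group appears in the coefficient ring of a virtually free group, and that its relations can be carried out by Andrews--Curtis moves.

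\section{Some combinatorial group theory}

We write $[u,v]=uvu^{-1}v^{-1}$. Let $\Delta_0$ be a finite connected simplicial 2--complex with fundamental group $Q$. By attaching new triangles along single edges we may assume that every edge lies in a triangle. Let $\Delta$ be obtained from $\Delta_0$ by attaching two further triangles $f_1$, $f_2$, each of which meets the rest only in a base vertex $o$.

Choose a maximal tree in the 1--skeleton of $\Delta$, and let $F$ be the fundamental group of this 1--skeleton. An oriented edge $e$ determines an element $t_e\in F$, which is trivial if $e$ lies in the tree. The remaining edges, each taken with one orientation, give a basis $\mathbf t$ of $F$. Let $\mathbf t_0$ be the part of $\mathbf t$ that comes from $\Delta_0$.

Order the vertices $u_0,u_1,u_2$ of each triangle $f$, taking $u_0=o$ for $f_1$ and $f_2$. Let $e_1,e_2,e_3$ be the oriented edges $u_0u_1$, $u_1u_2$, $u_2u_0$ and put $r_f=t_{e_1}t_{e_2}t_{e_3}$. Then
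$$Q=\langle \mathbf t \mid r_f\ (f\subset\Delta)\rangle=\langle \mathbf t_0 \mid r_f\ (f\subset\Delta_0)\rangle .$$
The three edges of $f$ are distinct and do not all lie in the tree, so some letter of $\mathbf t$ occurs exactly once in $r_f$.

For each triangle $f$ take a new letter $x_f$ and define words
$$x_{f,u_0}=x_f,\qquad x_{f,u_1}=t_{e_1}^{-1}x_ft_{e_1},\qquad x_{f,u_2}=(t_{e_1}t_{e_2})^{-1}x_f\,t_{e_1}t_{e_2}.$$
For each unordered pair $\{f,f'\}$ of distinct triangles that meet, choose one common vertex $v$ and put $c_{ff'}=[x_{f,v},x_{f',v}]$. We define
\begin{equation}\label{eq:H}
H=\langle \mathbf t,\ x_f \mid x_f^4,\ [x_f,r_f],\ c_{ff'}\rangle
\end{equation}
and $G=H*\langle s\rangle$, where $s$ has infinite order. Let $N$ be the kernel of the epimorphism $H\to Q$ that kills the $x_f$. It is the normal closure of the $x_f$ and the $r_f$.

\begin{lemma}\label{lem:graph}
The group $H$ is the fundamental group of a finite graph of finite groups in which all vertex and edge groups are non-trivial. In particular $H$ and $G$ are virtually free.
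\end{lemma}

\begin{proof}
The graph is the 1--skeleton of $\Delta$. To a vertex or edge $\sigma$ assign the group $A_\sigma=\bigoplus_{f\supset\sigma}\Z/4$, with the coordinate inclusions as edge maps. These groups are non-trivial. The fundamental group is generated by $\mathbf t$ and letters $x_{f,v}$, $v\in f$, subject to the relations
$$x_{f,v}^4=1,\qquad [x_{f,v},x_{f',v}]=1,\qquad t_e^{-1}x_{f,u}t_e=x_{f,v}\quad (e=uv\subset f).$$
For each $f$, two of the three relations of the last kind express $x_{f,u_1}$ and $x_{f,u_2}$ as above, and the third becomes $[x_f,r_f]=1$. The three power relations for $f$ are then conjugate. Two distinct triangles have at most two common vertices. If they have two, then they have a common edge $e$, and the two commutator relations are conjugate under $t_e$. Removing the redundant relations gives \eqref{eq:H}. Finally, the fundamental group of a finite graph of finite groups is virtually free \cite[II.2.6]{Serre}.
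\end{proof}

\begin{lemma}\label{lem:aut}
{\rm(a)} Every automorphism of $H$ preserves $N$.

{\rm(b)} Every automorphism of $G$ maps $H$ onto a conjugate of $H$.
\end{lemma}

\begin{proof}
(a) We show that $N$ is generated by the centralizers of the non-trivial elements of finite order. These centralizers generate a normal subgroup that contains all $x_f$ and $r_f$, and hence contains $N$. For the other inclusion consider the homomorphism
$$H\longrightarrow\Big(\bigoplus_f(\Z/4)[Q]\,\epsilon_f\Big)\rtimes Q$$
that sends $x_f$ to the basis element $\epsilon_f$ and each letter of $\mathbf t$ to its image in $Q$. An element $y\neq1$ of finite order is conjugate into some $A_v$. It therefore maps to a sum $\sum n_fq_f\epsilon_f$ with $q_f\in Q$, $n_f\in\Z/4$ and some $n_f\ne0$. If $h$ commutes with $y$, then the image of $h$ in $Q$ fixes this sum under left multiplication, and so is trivial.

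(b) Let $T$ be the Bass--Serre tree of the graph of groups in Lemma~\ref{lem:graph}. Let $T'$ be the Bass--Serre tree of $G$, regarded as an HNN extension of $H$ over the trivial group. Let $H$ act on $T'$ through an automorphism $\theta$ of $G$. Since $T'$ has trivial edge stabilizers, a non-trivial finite subgroup fixes exactly one vertex of $T'$. The stabilizers of adjacent vertices of $T$ intersect non-trivially, so all vertex stabilizers of $T$ fix the same vertex of $T'$. Since $H$ permutes these stabilizers by conjugation, it fixes that vertex too. After composing $\theta$ with an inner automorphism we thus have $\theta(H)\subseteq H$. The same argument for $\theta^{-1}$ gives $H\subseteq\theta^{-1}(H)\subseteq\gamma H\gamma^{-1}$ for some $\gamma\in G$. As $H$ fixes only one vertex of $T'$, we get $\gamma H\gamma^{-1}=H$, and hence $\theta(H)=H$.
\end{proof}

Put $a=x_{f_1}$ and $b=x_{f_2}$. Among the relators of \eqref{eq:H} are $a^4$, $b^4$ and $c_{f_1f_2}=[a,b]$. For an element $g$ of the free group $F*\langle s\rangle$, let $\mathcal P(g)$ be the presentation obtained from \eqref{eq:H} by adding the generator $s$ and replacing these three relators by
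\begin{equation}\label{eq:three}
a^4b^{-4},\qquad [a,b]a^4,\qquad \rho(g)=ga^8g^{-1}a^{-4}.
\end{equation}

\begin{lemma}\label{lem:present}
For every $g$ the relators \eqref{eq:three} have the same normal closure as $a^4$, $b^4$ and $[a,b]$. Hence $\mathcal P(g)$ presents $G$.
\end{lemma}

\begin{proof}
One inclusion is clear. Assume the relations \eqref{eq:three}. The second says that $bab^{-1}=a^5$, and by the first $a^4$ commutes with $b$. So $a^4=a^{20}$, that is $a^{16}=1$. Squaring $a^4=ga^8g^{-1}$ gives $a^8=1$, and the same relation then gives $a^4=1$. It follows that $b^4=[a,b]=1$.
\end{proof}

For a word $w$ in $\mathbf t_0$ we define
$$g_w=w\,s\,w\,s\,w\,s^{-2},\qquad \mathcal P_w=\mathcal P(g_w).$$
Note that $g_1=1$ and $\rho(1)=a^4$. So the complex $K=K_1$ is a wedge $K_H\vee S^1$, where $K_H$ is built on a presentation of $H$ that differs from \eqref{eq:H} by Andrews--Curtis moves.

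\begin{lemma}\label{lem:AC}
If $w=1$ in $Q$, then $\mathcal P_w$ and $\mathcal P_1$ are related by Andrews--Curtis moves. For arbitrary $w$ they become so related after a trivial relator is added to both.
\end{lemma}

\begin{proof}
Andrews--Curtis moves allow us to replace a relator by any word that equals it modulo the other relators. Let $f$ be a triangle of $\Delta_0$ and let $h,k\in F*\langle s\rangle$. We claim that $\mathcal P(hk)$ and $\mathcal P(hr_f^{\pm1}k)$ are related by such moves.

Put $u=ka^8k^{-1}$. By Lemma~\ref{lem:present}, $u$ is a consequence of the three relators \eqref{eq:three}. So in $\mathcal P(hk)$ we may replace $x_f^4$ by $x_f^4u^{-1}$. The relators $x_f^4u^{-1}$ and $[x_f,r_f]$ imply that $r_f$ commutes with $u$. Modulo these two relators we therefore have
$$\rho(hk)=huh^{-1}a^{-4}=hr_f^{\pm1}ur_f^{\mp1}h^{-1}a^{-4}=\rho(hr_f^{\pm1}k),$$
and we may replace $\rho(hk)$ by $\rho(hr_f^{\pm1}k)$. By Lemma~\ref{lem:present} again, $u$ is a consequence of the new triple \eqref{eq:three}. So we may change $x_f^4u^{-1}$ back to $x_f^4$. This proves the claim.

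If $w=1$ in $Q$, then $g_w$ is a product of conjugates of the $r_f^{\pm1}$ with $f\subset\Delta_0$. It is thus obtained from $1$ by finitely many insertions as in the claim, which proves the first statement. For the second, change the trivial relator into $a^4$ and then change $\rho(g_w)$ into the trivial relator. The result does not depend on $w$.
\end{proof}

\section{Some module theory}

Let $\Pi=Q*\langle s\rangle$ and consider the group rings
$$\Lambda_0=(\Z/4)[Q]\ \subset\ \Lambda=(\Z/4)[\Pi].$$
Killing the $x_f$ gives ring homomorphisms $\Z H\to\Lambda_0$ and $\Z G\to\Lambda$. The second factors through $\Z[F*\langle s\rangle]$.

By a \emph{$G$--complex} we mean a finite connected based CW--complex $Y$ with a chosen isomorphism $\pi_1(Y)\to G$. A \emph{$G$--map} is a based cellular map that induces the identity of $G$. We write $C(Y)$ for the cellular chain complex of the universal covering and put $C(Y;\Lambda)=\Lambda\otimes_{\Z G}C(Y)$. A 2--dimensional $G$--complex $L$ is \emph{$\Lambda$--Cockcroft} if $\pi_2(L)\subseteq C_2(L)$ maps to zero in $C_2(L;\Lambda)$. Equivalently, $\pi_2(L)\to H_2(L;\Lambda)$ is zero, so the property is preserved by $G$--maps that are homotopy equivalences. We use the same terms for $H$ and $\Lambda_0$.

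\begin{lemma}\label{lem:cock}
The complex $K_H$ is $\Lambda_0$--Cockcroft.
\end{lemma}

\begin{proof}
We may use the complex built on \eqref{eq:H} instead. Let $\widehat K$ be its covering with deck group $Q$. Each $x_f$ lifts to loops in $\widehat K$ and each $r_f$ lifts to closed paths. We have to show that every 2--cell $d$ of $\widehat K$ has coefficient divisible by 4 in every spherical cycle.

We will label the oriented edges of $\widehat K$ by elements of a group $E$, in such a way that the boundary of $d$ reads a central element $z$ of order 4 and the boundary of every other 2--cell reads the identity. This suffices. Indeed, a spherical cycle $\sum\varepsilon_id_i$ comes from an identity $\prod u_i(\partial d_i)^{\varepsilon_i}u_i^{-1}=1$ in the fundamental group of the 1--skeleton. Reading labels turns this identity into $z^m=1$, where $m$ is the coefficient of $d$. Edges that are not mentioned below are labeled by the identity.

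Suppose $d$ lifts $x_f^4$. Take $E=\Z/16$ and label the loop on the boundary of $d$ by a generator. All other lifts of power relators read the identity, and so do all lifts of commutators.

In the two remaining cases let $E$ be the group of upper unitriangular $3\times3$ matrices over $\Z/4$. It has generators $X$, $Y$ with $X^4=Y^4=1$ and with $[X,Y]$ central of order 4. Each loop will be labeled $X$, $Y$ or $1$, so all lifts of power relators read the identity.

Suppose $d$ lifts $[x_f,r_f]$. Label the $x_f$--loop on the boundary of $d$ by $X$. Choose a letter that occurs exactly once in $r_f$, and label the corresponding edge on the boundary of $d$ by $Y$. Then $\partial d$ reads $[X,Y^{\pm1}]$. Any other lift of a relator $[x_{f'},r_{f'}]$ involves a different loop, and so reads the identity. A lift of $c_{f'f''}$ reads a commutator of conjugates of the labels of an $x_{f'}$--loop and an $x_{f''}$--loop. Since $f'\ne f''$, one of these labels is trivial.

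Suppose $d$ lifts $c_{ff'}$. Label the $x_f$--loop and the $x_{f'}$--loop on the boundary of $d$ by $X$ and $Y$. Then $\partial d$ reads $[X,Y]$, and all lifts of the relators $[x_{f''},r_{f''}]$ read the identity. There is only one relator for the pair $\{f,f'\}$, and its different lifts involve different $x_f$--loops. So no lift of a relator $c_{f''f'''}$ other than $d$ involves both labeled loops.
\end{proof}

If $L$ is a 2--dimensional $H$--complex, we regard $L\vee S^1$ as a $G$--complex in which the circle represents $s$. Since $\pi_2(L\vee S^1)=\Z G\otimes_{\Z H}\pi_2(L)$, this wedge is $\Lambda$--Cockcroft whenever $L$ is $\Lambda_0$--Cockcroft. In particular $K$ is $\Lambda$--Cockcroft.

\begin{lemma}\label{lem:unique}
Let $L$ be $\Lambda$--Cockcroft and let $Y$ be a $G$--complex of any dimension. Any two $G$--maps $Y\to L$ induce chain homotopic maps $C(Y;\Lambda)\to C(L;\Lambda)$. Every $G$--map between $\Lambda$--Cockcroft complexes induces a chain equivalence over $\Lambda$. The same holds for $H$ and $\Lambda_0$.
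\end{lemma}

\begin{proof}
The augmented complex $C(L)\to\Z$ is exact in degrees at most one. So after a chain homotopy over $\Z G$ the two chain maps agree in degrees 0 and 1. Their difference in degree 2 then takes values in $\pi_2(L)$, and so vanishes over $\Lambda$. In higher degrees both maps are zero. For the second statement, note that between two 2--dimensional $G$--complexes there are $G$--maps in both directions, and apply the first statement to their composites.
\end{proof}

Let $S\subseteq K_1(\Lambda)$ be the subgroup generated by the images of $K_1(\Z G)$ and $K_1(\Lambda_0)$. It contains the classes of $\pm\Pi$. It is invariant under the involution of $K_1(\Lambda)$ given by conjugate transposition, where $\bar\gamma=\gamma^{-1}$ for $\gamma\in\Pi$. We write $K_1(\Lambda)/S$ additively.

For a chain equivalence $j$ of finite based free $\Lambda$--complexes, let $\tors(j)\in K_1(\Lambda)/S$ be the class of its torsion. We use the standard properties of torsion (see Cohen \cite{Cohen} and Milnor \cite{Milnor}). It depends only on the chain homotopy class, it is additive under composition and in based short exact sequences, and the dual of $j$ has torsion $\pm\overline{\tors(j)}$. By the choice of $S$, we have $\tors(j)=0$ if $j$ is induced from a chain equivalence over $\Z G$ or over $\Lambda_0$.

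The \emph{bias} of a $\Lambda$--Cockcroft complex $L$ is
$$\beta(L)=\tors\big(C(L;\Lambda)\to C(K;\Lambda)\big),$$
computed from any $G$--map $L\to K$. By Lemma~\ref{lem:unique} it is well defined, and a $G$--map $L\to L'$ of $\Lambda$--Cockcroft complexes has torsion $\beta(L)-\beta(L')$. If this map is a homotopy equivalence, then $\beta(L)=\beta(L')$.

Put $\lambda_w=2g_w-1\in\Lambda$. Since $4=0$ in $\Lambda$, we have $\lambda_w^2=1$. So $\lambda_w$ and $\bar\lambda_w$ are units whose classes in $K_1(\Lambda)/S$ have order at most two.

\begin{proposition}\label{prop:bias}
{\rm(a)} The complex $K_w$ is $\Lambda$--Cockcroft and $\beta(K_w)=[\lambda_w]$.

{\rm(b)} Let $K'$ be the complex $K$ with an arbitrary isomorphism $\pi_1(K)\to G$. Then $K'$ is $\Lambda$--Cockcroft and $\beta(K')=0$.
\end{proposition}

\begin{proof}
(a) The complexes $K_w$ and $K$ differ only in one 2--cell, attached along $\rho(g_w)$ and $a^4$ respectively. Since $\rho(g_w)=(g_wa^4g_w^{-1})^2(a^4)^{-1}$, the identity on the common subcomplex extends to a $G$--map $j\colon K_w\to K$ that multiplies the last basis element of $C_2$ by $2g_w-1$. Over $\Lambda$ this is an isomorphism of chain complexes with torsion $[\lambda_w]$. Since $j$ maps $\pi_2(K_w)$ into $\pi_2(K)$, it follows that $K_w$ is $\Lambda$--Cockcroft.

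(b) Inner automorphisms are induced by self homotopy equivalences. By Lemma~\ref{lem:aut}(b) we may therefore assume that the given isomorphism carries $\pi_1(K_H)$ onto $H$. Let $L$ be $K_H$ with the resulting $H$--structure. The circle of $K'$ represents an element $s'$ with $G=H*\langle s'\rangle$. There are $G$--maps $K'\to L\vee S^1$ and $L\vee S^1\to K'$ that are the identity on $K_H$ and send the circle to a loop representing $s'$ and $s$ respectively. They are inverse homotopy equivalences, so we may replace $K'$ by $L\vee S^1$.

By Lemma~\ref{lem:aut}(a), automorphisms of $H$ preserve the kernel of $\Z H\to\Lambda_0$. So $L$ is $\Lambda_0$--Cockcroft by Lemma~\ref{lem:cock}, and $L\vee S^1$ is $\Lambda$--Cockcroft. An $H$--map $h\colon L\to K_H$ is a chain equivalence over $\Lambda_0$ by Lemma~\ref{lem:unique}. The torsion of $h\vee\mathrm{id}\colon L\vee S^1\to K$ is the image of the torsion of $h$, and so lies in $S$.
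\end{proof}

It remains to detect $[\lambda_w]$. For this we use a logarithmic derivative, which is a component of the Dennis trace (see Loday \cite[Chapter 8]{Loday}).

\begin{lemma}\label{lem:trace}
If $w\neq1$ in $Q$, then $[\lambda_w]\neq0$ and $[\lambda_w]\ne[\bar\lambda_w]$ in $K_1(\Lambda)/S$.
\end{lemma}

\begin{proof}
Give $\Lambda\otimes\Lambda$, the tensor product over $\Z/4$, the bimodule structure $p(u\otimes v)q=pu\otimes vq$. Since $\Pi=Q*\langle s\rangle$, there is a unique additive map $D\colon\Lambda\to\Lambda\otimes\Lambda$ with
$$D(uv)=D(u)v+uD(v),\qquad D(\Lambda_0)=0,\qquad D(s)=1\otimes s.$$
It satisfies $D(s^{-1})=-s^{-1}\otimes1$. Define $\mu\colon\Lambda\otimes\Lambda\to\Lambda$ by $\mu(u\otimes v)=vu$. Then $\mu(p\xi)=\mu(\xi p)$ for all $p\in\Lambda$ and $\xi\in\Lambda\otimes\Lambda$. For an invertible matrix $U$ over $\Lambda$ put
$$\tau(U)=\mu\tr(U^{-1}DU)\in\Lambda,$$
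where $D$ is applied to each entry. We have
$$\tau(UV)=\mu\tr(V^{-1}U^{-1}(DU)V)+\mu\tr(V^{-1}DV)=\tau(U)+\tau(V).$$
So $\tau$ defines a homomorphism from $K_1(\Lambda)$ to the additive group of $\Lambda$.

Clearly $\tau$ vanishes on the image of $K_1(\Lambda_0)$, and $\tau(s)=1$. The image of $K_1(\Z G)$ lies in that of $K_1(\Z[F*\langle s\rangle])$. Free groups have trivial Whitehead group (Stallings \cite{Stallings}), so this image is generated by $\pm\Pi$. Hence $\tau(S)\subseteq(\Z/4)\cdot1$.

For $\gamma\in\Pi$ the unit $2\gamma-1$ is its own inverse, and $2(2\gamma-1)=2$. So $\tau(2\gamma-1)=2\mu(D\gamma)$. Since $D\gamma$ is a combination of terms $u\otimes v$ with $u,v\in\Pi$ and $uv=\gamma$, this element is supported on the conjugates of $\gamma$. For $\gamma=g_w$ we find
$$\tau(\lambda_w)=2\big(swsws^{-2}w+sws^{-2}wsw-s^{-1}wswsws^{-1}-wswsws^{-2}\big).$$
If $w\ne1$ in $Q$, the four words are distinct normal forms in the free product $\Pi$. So the non-trivial element $g_w$ has coefficient 2 in $\tau(\lambda_w)$. The cyclically reduced words $g_w$ and $g_w^{-1}$ have $s$--exponents $1,1,-2$ and $2,-1,-1$, so they are not conjugate. Hence $g_w$ has coefficient 0 in $\tau(\bar\lambda_w)$. Thus neither $\tau(\lambda_w)$ nor $\tau(\lambda_w)-\tau(\bar\lambda_w)$ lies in $\tau(S)$.
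\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G$ is virtually free by Lemma~\ref{lem:graph}. By Lemma~\ref{lem:present} the $\mathcal P_w$ present $G$ and have the same relation subgroup. Since $K_w$ is $\Lambda$--Cockcroft, the Hurewicz map $\pi_2(K_w)\to H_2(K_w;\Z/2)$ is zero. So $H_2(K_w;\Z/2)\to H_2(G;\Z/2)$ is an isomorphism. For any other finite 2--complex with fundamental group $G$ the corresponding map is onto, and the homology in lower degrees is the same. Hence $\chi(K_w)=\chi_{\min}(G)$.

Lemma~\ref{lem:AC} shows that (a) implies (b), and (b) implies (c). Suppose that there is a homotopy equivalence $K_w\to K$. We may take it to be based and cellular. It is then a $G$--map $K_w\to K'$ for a suitable isomorphism $\pi_1(K)\to G$. By Proposition~\ref{prop:bias} we get $[\lambda_w]=\beta(K_w)=\beta(K')=0$. So $w=1$ in $Q$ by Lemma~\ref{lem:trace}.
\end{proof}

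\section{Topological applications}

We now thicken the complexes $K_w$ and pass to the boundary. Let $n\ge4$. Let $V$ be the orientable $(n+1)$--dimensional handlebody with one 0--handle and one 1--handle for each generator of $\mathcal P_w$, and fix a spin structure on $V$. Since $\partial V$ has dimension at least 4, the relators of $\mathcal P_w$ are represented by disjoint embedded loops in $\partial V$ that are unique up to isotopy. Each loop has two framings, and the spin structure extends over a 2--handle for exactly one of them. Attaching 2--handles with these framings gives a smooth manifold $N_w\simeq K_w$. We put $M_w=\partial N_w$. It is a closed orientable $n$--manifold, and a triangulation of it can be computed from $w$.

Andrews--Curtis moves are realized by isotopies and handle slides \cite{AC}, which respect our choice of framings. So they do not change the diffeomorphism type of $M_w$. Adding a trivial relator replaces $M_w$ by $M_w\#(S^2\times S^{n-2})$.

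The manifold $N_w$ is built from $M_w\times[0,1]$ with handles of index at least $n-1$. So the composite $c\colon M_w\subset N_w\simeq K_w$ is $(n-2)$--connected. In particular $\pi_1(M_w)=G$. The loops and their framings can be chosen in the boundary of a 4--dimensional handlebody. Hence $N_w=W\times D^{n-3}$, where $W$ is a 4--manifold with spine $K_w$. This gives a map $i\colon K_w\to M_w$ with $ci\simeq\mathrm{id}$.

Consider the case $n=4$, in which $M=M_w$ is the double $W\cup W'$. For a $G$--complex $Y$ let $C^{4-*}(Y)$ denote the dual of $C(Y)$, with the $k$--cochains placed in degree $4-k$. Let $P_M\colon C^{4-*}(M)\to C(M)$ be the cap product with the fundamental class, and put
$$c^!=P_M\circ c^*\colon C^{4-*}(K_w)\to C(M).$$

\begin{lemma}\label{lem:double}
The map $\alpha=(i,c^!)\colon C(K_w)\oplus C^{4-*}(K_w)\to C(M)$ is a chain equivalence over $\Z G$, and $c\alpha$ is chain homotopic to the projection onto the first summand.
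\end{lemma}

\begin{proof}
The map $i$ is a homotopy equivalence onto $W$. The composite of $c^!$ with $C(M)\to C(M,W)\simeq C(W',\partial W')$ is $(c|_{W'})^*$ followed by Poincar\'e--Lefschetz duality for $W'$. It is an equivalence, because $c|_{W'}$ is a homotopy equivalence. The first statement now follows from the exact sequence of the pair $(M,W)$. By naturality, $cc^!$ is chain homotopic to the cap product with $c_*[M]\in H_4(K_w)=0$. Together with $ci\simeq\mathrm{id}$ this gives the second statement.
\end{proof}

\begin{thm}\label{thm:manifolds}
Let $n\geq4$. If $w=1$ in $Q$, then $M_w$ is diffeomorphic to $M_1$. If $w\neq1$ in $Q$, then $M_w$ is not homotopy equivalent to $M_1$. The manifolds $M_w\#(S^2\times S^{n-2})$ are all diffeomorphic.
\end{thm}

\begin{proof}
The first and last statements follow from Lemma~\ref{lem:AC}. Suppose that $\varphi\colon M_w\to M_1$ is a homotopy equivalence. We write $c'$ and $\alpha'$ for the maps that belong to $M_1$, and show that $w=1$ in $Q$.

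If $n\ge5$, then $c$, $i$ and $c'$ induce isomorphisms on $\pi_1$ and $\pi_2$. So does $c'\varphi i\colon K_w\to K_1$. Such a map of 2--complexes is a homotopy equivalence, and Theorem~\ref{thm:main} applies.

Let $n=4$. Choose the isomorphism $\pi_1(M_1)=\pi_1(K)\to G$ so that $\varphi$ is a $G$--map, and let $K'$ be the resulting $G$--complex. Let $j\colon K_w\to K'$ be a $G$--map. From now on all chain complexes have coefficients in $\Lambda$. By Proposition~\ref{prop:bias} and Lemma~\ref{lem:unique}, $j$ is a chain equivalence with $\tors(j)=[\lambda_w]$, and
$$c'\varphi\simeq jc.$$
Since $\varphi$ has degree $\pm1$, we have $\varphi P_{M_w}\varphi^*\simeq\pm P_{M_1}$. It follows that
$$\varphi\,c^!j^*=\varphi P_{M_w}(jc)^*\simeq\varphi P_{M_w}\varphi^*(c')^*\simeq\pm(c')^!.$$
Consider the chain equivalence
$$(\alpha')^{-1}\varphi\alpha\colon C(K_w)\oplus C^{4-*}(K_w)\longrightarrow C(K')\oplus C^{4-*}(K').$$
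By the last formula it maps, up to chain homotopy, the second summand to the second summand by $\pm(j^*)^{-1}$. By Lemma~\ref{lem:double} its component between the first summands is $c'\varphi i\simeq jci\simeq j$. So it is triangular, and its torsion is
$$\tors(j)-\tors(j^*)=[\lambda_w]-[\bar\lambda_w].$$
Signs do not matter here, because both classes have order at most two. On the other hand $\alpha$, $\alpha'$ and $\varphi$ are chain equivalences over $\Z G$, so this torsion is zero. By Lemma~\ref{lem:trace}, $w=1$ in $Q$.
\end{proof}

Choosing $Q$ with unsolvable word problem we obtain the following result.

\begin{corollary}\label{cor:manifolds}
There is a virtually free group $G$ with the following property. For every $n\ge4$ there is a closed smooth $n$--manifold $M$ with fundamental group $G$ such that no algorithm decides whether a closed smooth $n$--manifold $M'$ with fundamental group $G$ is homotopy equivalent, homeomorphic, or diffeomorphic to $M$. This remains true if $M'\#(S^2\times S^{n-2})$ is known to be diffeomorphic to $M\#(S^2\times S^{n-2})$.
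\end{corollary}

In Markov's theorem \cite{Markov} the manifolds cannot be told apart because their fundamental groups cannot. Nabutovsky and Weinberger \cite{NW} showed that a simply connected manifold of dimension at least 5 can be recognized among simply connected manifolds. Corollary~\ref{cor:manifolds} shows that this does not extend to a fixed virtually free fundamental group.

Our method does not apply to groups of geometric dimension 2, such as those studied in \cite{HJ}. For these groups the second homotopy modules are stably free, and no complex above the minimal level has the Cockcroft property. We do not know whether the homotopy problem is undecidable for some hyperbolic group of geometric dimension 2.

\end{document}
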